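\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{$E_{n}$ representations from curve counting\\ on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $27$ lines on a cubic surface are the weights of a representation of $E_{6}$. We prove that the same holds for curves of every genus and every degree. Let $X_{n}$ be a general blowup of $\mathbb{P}^{2}$ at $3\leq n\leq 8$ points. For fixed genus and anticanonical degree, the Severi degrees of $X_{n}$ are the weight multiplicities of a representation of $E_{n}$, which we construct using vanishing cycles.

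We also show that the refined BPS numbers of $X_{n}$ are weight multiplicities of $E_{n}$. For $n=9$ we obtain representations of $\widehat{E}_{8}$ from the perverse Betti numbers.
\end{abstract}

\section{Introduction}

Given a del Pezzo surface $X_{n}$ of degree $9-n$ with $n\geq 3$, the lattice $K^{\perp }\subset Pic(X_{n})$ contains a root system $\Phi $ of type $E_{n}$. It determines a Lie algebra bundle \cite{FM}\cite{L},
\begin{equation*}
\mathcal{E}_{0}^{E_{n}}=O^{\oplus n}\oplus \bigoplus_{\alpha \in \Phi }O(\alpha ).
\end{equation*}
The affine case $E_{9}=\widehat{E}_{8}$ is studied by Chen and Leung in \cite{CL}. A basic aim of this theory, surveyed in \cite{CL2}, is to describe the curves on the surface by the representation theory of the Lie algebra.

When the curves are lines $(n\leq 7)$ or fibers of rulings $(n\leq 6)$, their classes are the weights of a representation, and the sum of their line bundles is a module over $\mathcal{E}_{0}^{E_{n}}$ \cite{L}. Here each class counts once. A general class $\beta $, of degree $k=-K\cdot \beta $, should be counted with its \emph{Severi degree} $N_{g,\beta }$. This is the number of integral curves of geometric genus $g$ in $|\beta |$ through $k-1+g$ general points of a general $X_{n}$. These numbers are also the Gromov--Witten invariants of $X_{n}$ \cite{GP}\cite{V}, and they include all Severi degrees of $\mathbb{P}^{2}$.

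When $X_{n}$ degenerates to a surface with one $(-2)$-curve, the limits of the counted curves occur with binomial multiplicities, by the formula of Abramovich--Bertram and Vakil \cite{AB}\cite{V}. These are weight multiplicities of $\mathfrak{sl}_{2}$. However, being a character of each root $\mathfrak{sl}_{2}$ is much weaker than being a character of $E_{n}$. For example, if the $240$ roots of $E_{8}$ have multiplicity one, the first condition asks that the zero weight have multiplicity at least $1$, and the second at least $8$. Our main result is that the stronger condition always holds.

\begin{theorem}
\label{main}$($Theorem \ref{local} and Corollary \ref{bundle}$)$ Let $3\leq n\leq 8$, $g\geq 0$ and $k\geq 1$.

$(i)$ There is a finite dimensional representation $V_{g,k}=\bigoplus_{-K\cdot \beta =k}V_{g,k}(\beta )$ of $E_{n}$ whose weight spaces satisfy
\begin{equation*}
\dim V_{g,k}(\beta )=N_{g,\beta }.
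\end{equation*}

$(ii)$ The bundle $\bigoplus_{-K\cdot \beta =k}O(\beta )^{\oplus N_{g,\beta }}$ is a representation bundle of $\mathcal{E}_{0}^{E_{n}}$.
\end{theorem}

For example, the genus zero numbers of \cite{GP} give the following decompositions.
\begin{equation*}
\begin{array}{c|c|l|l}
n & k & \sum_{\beta }N_{0,\beta } & V_{0,k} \\ \hline
6 & 1 & 27 & \mathbf{27} \\
6 & 3 & 72+12 & \mathbf{78}\oplus \mathbf{1}^{\oplus 6} \\
7 & 2 & 126+12 & \mathbf{133}\oplus \mathbf{1}^{\oplus 5} \\
8 & 1 & 240+12 & \mathbf{248}\oplus \mathbf{1}^{\oplus 4} \\
8 & 2 & 2160+240\cdot 12+90 & \mathbf{3875}\oplus \mathbf{248}^{\oplus 5}\oplus \mathbf{1}^{\oplus 15}
\end{array}
\end{equation*}

When a surface contains an (affine) $ADE$ curve, Yoshioka \cite{Y}, following Nakajima \cite{N}\cite{N2}, uses Hecke correspondences to make the Lie algebra act on the homology of moduli spaces of sheaves, including one dimensional sheaves. This is the closest earlier work, and we use the same correspondences. The dimensions of those homology groups are not the Severi degrees. One can recover curve counts from Euler characteristics of compactified Jacobians \cite{B}\cite{FGS}, but alternating sums give only virtual representations.

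To remove the signs, we construct a holomorphic function on the space of sheaves whose supports pass through the given points. Near each limit curve, its critical locus consists of one Jacobian for each curve of genus $g$, with no contribution from curves of higher genus. One cohomology group of its vanishing cycles then counts the curves exactly, and the Hecke correspondences act on this group. The underlying relation between the differential of the support map and curves of fixed geometric genus goes back to \cite{FGS}; see also \cite{MS}.

In the last part of the paper we consider the refined BPS numbers $N_{\beta }^{j_{L},j_{R}}$. Following \cite{HST}, they are defined from the perverse Betti numbers $b_{\beta }^{i,j}$ of the moduli spaces of sheaves. Representations of $E_{n}$ were observed in low degrees in the physics computations of \cite{HKP}.

\begin{theorem}
$($Theorem \ref{BPS}$)$ Fix $k\geq 1$ and let $\beta $ run over the classes of degree $k$.

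$(i)$ For $3\leq n\leq 9$ and each $(i,j)$, the $b_{\beta }^{i,j}$ are the weight multiplicities of an integrable representation of $E_{n}$. For $n=9$ it has level $k$.

$(ii)$ For $3\leq n\leq 8$ and each $(j_{L},j_{R})$, the same holds for the $N_{\beta }^{j_{L},j_{R}}$.
\end{theorem}

The paper is arranged in the following way. Section 2 sets up the Hecke operators on complexes over linear systems. Section 3 constructs the function, finds its critical points and proves Theorem \ref{main}. Section 4 treats BPS numbers. The appendix collects standard facts on convolution and vanishing cycles.

Notations: we work over $\mathbb{C}$, and cohomology has complex coefficients. The degree of a class $\beta $ is $\deg \beta =-K\cdot \beta $. For an integral curve $A$, we write $\nu :\widetilde{A}\rightarrow A$ for its normalization, and its genus means the genus of $\widetilde{A}$.

\section{$E_{n}$ actions from $E_{n}$ curves}

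In this section $3\leq n\leq 9$, and all classes $\beta $ have positive degree.

\subsection{Surfaces with an $E_{n}$ curve}

Fix a smooth plane cubic $E$ with a flex $o$. For $p=(p_{1},\ldots ,p_{n})\in E^{n}$, let $X_{p}$ be obtained from $\mathbb{P}^{2}$ by blowing up the $p_{i}$ one after another on the strict transform of $E$. These surfaces form a smooth projective family over $E^{n}$. Their Picard groups have the usual basis $h,l_{1},\ldots ,l_{n}$. Since $E\in |-K|$ is irreducible and $E^{2}\geq 0$, the class $-K$ is nef.

Put $Y=X_{(o,\ldots ,o)}$. It contains smooth $(-2)$-curves
\begin{equation*}
C_{i}=l_{i}-l_{i+1}\quad (1\leq i<n),\qquad C_{n}=h-l_{1}-l_{2}-l_{3},
\end{equation*}
whose dual graph is the Dynkin diagram of $E_{n}$. They form a basis of $K^{\perp }$, and together with $l_{n}$ a basis of $Pic(Y)$. When $n\leq 8$, the lattice $K^{\perp }$ is negative definite and the $C_{i}$ are the only integral curves of degree zero in $Y$.

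\begin{definition}
\label{rep}A representation of degree $k$ is an integrable representation $V=\bigoplus_{\deg \beta =k}V(\beta )$ of $E_{n}$, with $\dim V(\beta )<\infty $, on which the Chevalley generators satisfy
\begin{equation*}
h_{i}|_{V(\beta )}=\beta \cdot C_{i},\qquad e_{i}V(\beta )\subset V(\beta -C_{i}),\qquad f_{i}V(\beta )\subset V(\beta +C_{i}).
\end{equation*}
\end{definition}

For $n\leq 8$ the $V(\beta )$ are the weight spaces. For $n=9$, the Lie algebra $E_{9}$ is the centrally extended loop algebra, and the $V(\beta )$ are the weight spaces once the degree operator is included. The level is $k$, because $-K$ is the primitive positive isotropic combination of the $C_{i}$.

\subsection{Stable sheaves}

A one dimensional sheaf $F$ with $\chi (F)=1$ is stable, for any polarization, exactly when every proper subsheaf has $\chi \leq 0$. Equivalently, every nonzero quotient has $\chi \geq 1$. Such sheaves with $c_{1}=\beta $ have a projective fine moduli space $M(\beta )$, which can also be formed in families \cite{S}. The Fitting support defines a morphism
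\begin{equation*}
\pi :M(\beta )\rightarrow |\beta |.
\end{equation*}
For one dimensional sheaves, Riemann--Roch gives $\chi (F_{1},F_{2})=-c_{1}(F_{1})\cdot c_{1}(F_{2})$. Below, stable sheaves always have $\chi =1$ and positive degree.

\begin{lemma}
\label{ext}For stable sheaves $F_{1},F_{2}$ on $X_{p}$, we have
\begin{equation*}
Ext^{2}(F_{1},F_{2})^{\ast }=Hom(F_{2},F_{1}\otimes K)=0.
\end{equation*}
Hence the spaces $M(\beta )$ form a smooth projective family over $E^{n}$ of relative dimension $\beta ^{2}+1$.
\end{lemma}

\begin{proof}
The image $I$ of a nonzero map has $\chi (I)\geq 1$. As $-K$ is nef, $I\otimes K^{-1}\subset F_{1}$ also has $\chi \geq 1$, so it equals $F_{1}$. Then $\chi (I)=1-\deg c_{1}(F_{1})\leq 0$, a contradiction.
\end{proof}

We now work on $Y$ and put $S_{i}=O_{C_{i}}(-1)$. We have $\chi (S_{i})=0$ and $S_{i}\otimes K\cong S_{i}$, and the groups $Ext^{\ast }(S_{i},S_{i})$ have dimensions $1,0,1$. For stable $F$, stability gives $Hom(F,S_{i})=0$, so $Ext^{2}(S_{i},F)=0$.

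Let $T$ be $S_{i}$ or $S_{i}\oplus S_{j}$. We call an element of $Hom(T,F)$ or $Ext^{1}(F,T)$ \emph{nondegenerate} if its components are nonzero, and are linearly independent in the case $T=S_{i}\oplus S_{i}$.

\begin{lemma}
\label{modify}A nondegenerate map from $T$ to a stable sheaf is injective. Its cokernel is stable and the resulting extension class is nondegenerate. Conversely, a nondegenerate extension $0\rightarrow T\rightarrow F\rightarrow F^{\prime }\rightarrow 0$ of a stable sheaf $F^{\prime }$ is stable.
\end{lemma}

\begin{proof}
Since $T$ is polystable, each of its subsheaves has $\chi \leq 0$, with equality only for direct summands. The image of $T\rightarrow F$ is a proper subsheaf, so the kernel has $\chi \geq 0$. Thus the kernel is a direct summand, and it vanishes by nondegeneracy. The cokernel is stable because its quotients are quotients of $F$. The extension class is nondegenerate because $Hom(F,S_{i})=Hom(F,S_{j})=0$.

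Conversely, let $G\subset F$ have $\chi (G)\geq 1$. Since $\chi (G\cap T)\leq 0$, the sheaf $G$ surjects onto $F^{\prime }$ and $\chi (G\cap T)=0$. So $G\cap T$ is a direct summand, and the extension splits modulo this summand. Nondegeneracy forces $G\supset T$, that is, $G=F$.
\end{proof}

\subsection{Hecke operators}

Let $Z_{i}(\beta )$ be the moduli space of nonsplit sequences
\begin{equation*}
0\rightarrow S_{i}\rightarrow F\rightarrow F^{\prime }\rightarrow 0,\qquad F\in M(\beta +C_{i}),\quad F^{\prime }\in M(\beta ),
\end{equation*}
up to scalars. On each moduli space, the groups $Ext^{\ast }(S_{i},-)$ are computed universally by a complex of vector bundles $U_{0}\rightarrow U_{1}$. Over $M(\beta +C_{i})$, the space $Z_{i}(\beta )$ is the scheme of lines in the kernel of this map. Over $M(\beta )$ it is, by Serre duality, the scheme of lines in the kernel of the transpose.

\begin{lemma}
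\label{smooth}The scheme of pairs consisting of $F\in M(\beta )$ and a nondegenerate map $T\rightarrow F$ is smooth of dimension $\dim M(\beta )+\chi (T,F)$. In particular, $Z_{i}(\beta )$ is smooth of dimension
\begin{equation*}
\beta ^{2}+\beta \cdot C_{i}=\tfrac{1}{2}\left( \dim M(\beta )+\dim M(\beta +C_{i})\right) .
\end{equation*}
\end{lemma}

\begin{proof}
Take the complex $U_{0}\rightarrow U_{1}$ for $T$. Our scheme is open in the zero scheme of the tautological section of $U_{1}$ on the total space of $U_{0}$. The cokernel of the derivative of this section is the cokernel of $Ext^{1}(F,F)\rightarrow Ext^{1}(T,F)$. It embeds in $Ext^{2}(F/T,F)$, which is zero by Lemmas \ref{ext} and \ref{modify}.
\end{proof}

Define a constructible complex on $|\beta |$ by
\begin{equation*}
\mathcal{A}_{\beta }:=R\pi _{\ast }\mathbb{C}_{M(\beta )}[\beta ^{2}+1].
\end{equation*}
Adding the curves $C_{i}$ embeds $|\beta |$ in $|\beta +\sum a_{i}C_{i}|$ for $a_{i}\geq 0$. We regard $\mathcal{A}_{\beta }$ as a complex on any of these larger spaces. Fitting supports are additive, so $Z_{i}(\beta )$ maps to the fiber product of $M(\beta )$ and $M(\beta +C_{i})$ over $|\beta +C_{i}|$. Its fundamental class therefore gives morphisms (Appendix)
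\begin{equation*}
e_{i}^{\prime }:\mathcal{A}_{\beta +C_{i}}\rightarrow \mathcal{A}_{\beta },\qquad f_{i}^{\prime }:\mathcal{A}_{\beta }\rightarrow \mathcal{A}_{\beta +C_{i}}.
\end{equation*}
Choose linear maps $\sigma _{i}:Pic(Y)\rightarrow \mathbb{Z}$ with $\sigma _{i}(C_{j})=C_{i}\cdot C_{j}$ for $j<i$ and $\sigma _{i}(C_{j})=0$ for $j\geq i$. For the two morphisms just displayed, set
\begin{equation*}
e_{i}=(-1)^{\sigma _{i}(\beta )}e_{i}^{\prime },\qquad f_{i}=(-1)^{\sigma _{i}(\beta )+\beta \cdot C_{i}+1}f_{i}^{\prime }.
\end{equation*}

\begin{proposition}
\label{Hecke}On $\mathcal{A}_{\beta }$ we have $e_{i}f_{j}-f_{j}e_{i}=\delta _{ij}(\beta \cdot C_{i})$.
\end{proposition}

The argument is that of \cite{N}\cite{N2}\cite{Y}. We give it because we need the relation over the linear system, and not only in global homology.

\medskip

\begin{proof}
The composition $e_{i}^{\prime }f_{j}^{\prime }$ is computed on the fiber product of two Hecke correspondences, which parametrizes a sheaf $F$ with maps from $S_{i}$ and $S_{j}$, up to scalars. The composition $f_{j}^{\prime }e_{i}^{\prime }$ is computed on the fiber product which parametrizes a sheaf $F^{\prime }$ with extensions by $S_{i}$ and $S_{j}$.

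By Lemma \ref{modify}, the nondegenerate loci in these two schemes are isomorphic. In one direction we take $F^{\prime }=F/(S_{i}\oplus S_{j})$. In the other we take the fiber product of the two extensions over $F^{\prime }$. Both constructions work in families and preserve the pair $(F/S_{j},F/S_{i})$. By Lemma \ref{smooth} this common locus is smooth of the expected dimension, so both intersections are transverse there.

If $i\neq j$, there is no degenerate locus, and $e_{i}^{\prime }f_{j}^{\prime }=f_{j}^{\prime }e_{i}^{\prime }$. The signs preserve this equality because $\sigma _{i}(C_{j})+\sigma _{j}(C_{i})+C_{i}\cdot C_{j}$ is even.

If $i=j$, the degenerate loci map to the diagonal of $M(\beta )\times M(\beta )$. So $e_{i}^{\prime }f_{i}^{\prime }-f_{i}^{\prime }e_{i}^{\prime }$ is a linear combination of the components of the diagonal. Put $w=\beta \cdot C_{i}$ and $S=S_{i}$. It remains to show that each coefficient is $(-1)^{w-1}w$, and we may compute it at a general $F\in M(\beta )$.

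$(a)$ Suppose $w\geq 0$. Since $\dim Z_{i}(\beta -C_{i})=\beta ^{2}-w<\dim M(\beta )$, we have $Hom(S,F)=0$. Thus only $e_{i}^{\prime }f_{i}^{\prime }$ contributes. Near $F$, the space $Z_{i}(\beta )$ is a $\mathbb{P}^{w-1}$-bundle, empty if $w=0$. It embeds in $M(\beta +C_{i})$ as an open part of the locus where $U_{0}\rightarrow U_{1}$ has one dimensional kernel. Its normal bundle is $Hom(\ker ,\mathrm{coker})$.

On the fiber $\mathbb{P}^{w-1}$, the universal extension of $F$ by $S\boxtimes O(1)$ gives
\begin{equation*}
\ker =O(1),\qquad 0\rightarrow \mathrm{coker}\rightarrow O^{\oplus w}\rightarrow O(1)\rightarrow 0.
\end{equation*}
The normal bundle has total Chern class $(1-H)^{w}$ on this fiber, where $H$ is the hyperplane class. By the self-intersection formula, the coefficient is $(-1)^{w-1}w$.

$(b)$ Suppose $w=-m<0$. Now $\dim Z_{i}(\beta )<\dim M(\beta )$, so $Ext^{1}(S,F)=0$ and only $f_{i}^{\prime }e_{i}^{\prime }$ contributes. Near $F$, the space $Z_{i}(\beta -C_{i})$ is a $\mathbb{P}^{m-1}$-bundle. It embeds in $M(\beta -C_{i})$ as an open part of the locus with one dimensional cokernel. The universal quotient of $F$ by $S\boxtimes O(-1)$ gives $\ker =O^{\oplus m}/O(-1)$ and $\mathrm{coker}=O(-1)$. The normal bundle has total Chern class $(1-H)^{m}$, and the coefficient is $-(-1)^{m-1}m=(-1)^{w-1}w$.
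\end{proof}

\begin{corollary}
\label{functor}Applying an additive $\mathbb{C}$-linear functor with finite dimensional values to the complexes $\mathcal{A}_{\beta }$, $\deg \beta =k$, gives a representation of degree $k$.
\end{corollary}

\begin{proof}
We have $\mathcal{A}_{\beta +mC_{i}}=0$ for $|m|\gg 0$, since $(\beta +mC_{i})^{2}+1<0$. So $e_{i}$ and $f_{i}$ are locally nilpotent. The Serre relations then follow from Proposition \ref{Hecke} (Appendix).
\end{proof}

\section{Curves of genus $g$ on $X_{n}$ with $n\leq 8$}

In this section we fix $3\leq n\leq 8$, $g\geq 0$ and $k\geq 1$, and we put $r=k-1+g$. Only finitely many classes satisfy $1\leq \deg \beta \leq k$ and $\beta ^{2}\geq -1$. They include the classes of all integral curves and all stable sheaves of these degrees.

\subsection{Review of Severi varieties}

\begin{lemma}
\label{general}General points $x_{1},\ldots ,x_{r}$ of any $X_{p}$ have the following properties.

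$(i)$ They avoid the curves of degree zero. An integral curve of degree $1\leq k^{\prime }\leq k$ and genus $g^{\prime }$ contains at most $k^{\prime }-1+g^{\prime }$ of them.

$(ii)$ Only finitely many integral curves $A$ of degree $k$ and genus $g$ contain all of them. Each such $A$ is smooth at these points, and for $D=x_{1}+\cdots +x_{r}$,
\begin{equation}
H^{0}(\widetilde{A},\nu ^{\ast }K(D))=H^{1}(\widetilde{A},\nu ^{\ast }K(D))=0.  \label{vanish}
\end{equation}

$(iii)$ These curves are immersed if $k\geq 2$, or if $X_{p}$ is a general del Pezzo surface.
\end{lemma}

\begin{proof}
We use the Arbarello--Cornalba bound (see \cite[\S 2]{CH}): an irreducible family of integral curves of constant genus has dimension at most $h^{0}(N_{\nu }/\text{torsion})$. Here $N_{\nu }$ is the normal sheaf of the normalization of a general member.

Suppose the curves have degree $k^{\prime }$ and genus $g^{\prime }$, and the torsion has length $b$. Then this line bundle has degree $2g^{\prime }-2+k^{\prime }-b$. So the family has dimension at most $\max (g^{\prime },k^{\prime }-1+g^{\prime }-b)$. This proves $(i)$, the finiteness in $(ii)$, and $(iii)$ for $k\geq 2$.

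On a del Pezzo surface, a curve of degree one is a line or, for $n=8$, a member of $|-K|$. On a general surface these members are at worst nodal. This completes $(iii)$.

Finally, $\nu ^{\ast }K(D)$ has degree $g-1$, and $r\geq g$. Hence for fixed $A$, a general $r$-tuple in $A$ consists of smooth points and satisfies (\ref{vanish}). The remaining pairs $(A,(x_{a}))$ form a family of dimension less than $2r$, which cannot dominate $X_{p}^{r}$.
\end{proof}

\subsection{Limits of curves on $Y$}

Choose $E$ to be a smooth cubic through the blowup points of a general del Pezzo surface. Then a general member of our family, with $r$ general points, computes the numbers $N_{g,\beta }$ and satisfies all of Lemma \ref{general}.

Fix general points $x_{1},\ldots ,x_{r}\in Y$. The space of pointed members of the family is smooth and connected. So we can choose a family $\mathcal{X}\rightarrow \Delta $ over a small disc in an algebraic curve, with sections $x_{a}(t)$, such that $(X_{0},x_{a}(0))=(Y,x_{a})$ and the other pointed fibers are general in the above sense.

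Let $\mathcal{G}$ be the finite set of integral curves in $Y$ of degree $k$ and genus $g$ through the $x_{a}$. Given $\gamma \in \mathcal{G}$ and a class $\beta $ of degree $k$, there is a unique divisor
\begin{equation*}
\Gamma (\gamma ,\beta )=\gamma +\sum a_{i}C_{i},\qquad a_{i}\in \mathbb{Z},
\end{equation*}
of class $\beta $. It need not be effective.

\begin{lemma}
\label{limit}As $t\rightarrow 0$, each of the $N_{g,\beta }$ curves through the $x_{a}(t)$ converges to $\Gamma (\gamma ,\beta )$ for some $\gamma \in \mathcal{G}$.
\end{lemma}

\begin{proof}
Let $A_{1},\ldots ,A_{m}$ be the distinct components of positive degree of a limit divisor, with degrees $k_{j}$ and genera $g_{j}$. Then $m\geq 1$ and $\sum k_{j}\leq k$. Stable reduction gives $\sum g_{j}\leq g$. These components contain all the $x_{a}$, so Lemma \ref{general}$(i)$ gives
\begin{equation*}
k-1+g\leq \sum (k_{j}-1+g_{j})\leq k-m+g.
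\end{equation*}
Hence $m=1$, $k_{1}=k$ and $g_{1}=g$. In particular $A_{1}$ has multiplicity one.
\end{proof}

Let $m(\gamma ,\beta )$ be the number of these curves which converge to $\Gamma (\gamma ,\beta )$. Thus
\begin{equation}
N_{g,\beta }=\sum_{\gamma \in \mathcal{G}}m(\gamma ,\beta ).  \label{sum}
\end{equation}
The main result of this section is that each $\gamma $ contributes a representation.

\begin{theorem}
\label{local}For each $\gamma \in \mathcal{G}$, there is a representation $V_{\gamma }$ of $E_{n}$ of degree $k$ with $\dim V_{\gamma }(\beta )=m(\gamma ,\beta )$ for all $\beta $.
\end{theorem}

We define $V_{\gamma }$ in \S 3.3. The key geometric step is in \S 3.4, and the proof is completed in \S 3.5.

\subsection{Construction of $V_{\gamma }$}

For large $m$, the system $|-mK_{Y}|$ has no base points and maps $Y$ onto its anticanonical model, contracting exactly the $C_{i}$. Also $H^{1}(Y,-mK_{Y})=0$ \cite{De}. After shrinking $\Delta $, the systems $|-mK|$ and $|-(m+1)K|$ therefore define a morphism
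\begin{equation*}
\psi :\mathcal{X}\rightarrow \mathbb{P}^{m_{1}}\times \mathbb{P}^{m_{2}}\quad \text{with}\quad K=\psi ^{\ast }J,\quad J=O(1,-1).
\end{equation*}
Let $P$ be the $\mathbb{P}^{1}$-bundle obtained by adding a section at infinity to the total space of $J$. An integral curve $A\subset X_{t}$ and a meromorphic section of $\nu ^{\ast }K$ determine a \emph{lift} $\widetilde{A}\rightarrow P$.

\begin{lemma}
\label{theta}Fix $\gamma \in \mathcal{G}$. There are further smooth points $x_{r+1},\ldots ,x_{s}$ of $\gamma $, outside the $C_{i}$, and a section
\begin{equation*}
\theta \in H^{0}(\widetilde{\gamma },\nu ^{\ast }K(x_{1}+\cdots +x_{s}))
\end{equation*}
with a pole at each $x_{a}$, whose lift $\widetilde{\gamma }\rightarrow P$ is an embedding.
\end{lemma}

\begin{proof}
Let $\Sigma \subset \widetilde{\gamma }$ be the finite set lying over the singular points of $\gamma $ and over the $C_{i}$. At a point outside $\Sigma $, the map $\psi \nu $ is unramified and no other point has the same image. For $s$ large, the displayed line bundle has no base points, and its sections have arbitrary $1$-jets along $\Sigma $. A general section therefore has all the required poles. In local trivializations of $J$, it separates the points of $\Sigma $ and has nonzero derivative at each of them.
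\end{proof}

For $1\leq a\leq s$, choose coordinates $(z,w,t)$ on $\mathcal{X}$ centered at $x_{a}$, with $\gamma $ transverse to $z=0$. For $a\leq r$, arrange that $x_{a}(t)=(0,0,t)$.

Suppose $\Gamma =\Gamma (\gamma ,\beta )$ is effective. Then each divisor $B\subset X_{t}$ close to $\Gamma $ is a graph $w=w_{B}(z)$ in this chart. Put
\begin{equation*}
y_{a}(B)=w_{B}(0).
\end{equation*}
Let $D^{\prime }$ be the divisor on $B$ formed by the $s$ points $(0,y_{a}(B))$. If a section of $K(D^{\prime })$ on $B$ has the form $(c/z+\text{holomorphic})\,dz\wedge dw$ in the $a$-th chart, we call $c$ its $a$-th \emph{residue}.

Let $\lambda _{a}$ be the residues of $\theta $. Near $\Gamma $, define
\begin{equation*}
\Lambda =\{y_{1}=\cdots =y_{r}=0\},\qquad \ell =\sum_{a=r+1}^{s}\lambda _{a}y_{a}.
\end{equation*}
The fiber $\Lambda _{t}$ consists of the nearby divisors through $x_{1}(t),\ldots ,x_{r}(t)$. Let $\phi _{\ell }$ be the vanishing cycle functor, normalized as in the Appendix.

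\begin{definition}
We set $V_{\gamma }(\beta )=H^{-r-g}\left( \phi _{\ell }(\mathcal{A}_{\beta }|_{\Lambda _{0}})_{\Gamma }\right) $ if $\Gamma $ is effective, and $V_{\gamma }(\beta )=0$ otherwise.
\end{definition}

\begin{proposition}
\label{isrep}$V_{\gamma }=\bigoplus_{\beta }V_{\gamma }(\beta )$ is a representation of degree $k$.
\end{proposition}

\begin{proof}
For $N$ large, all the nonzero $\mathcal{A}_{\beta }$ of degree $k$ are complexes on the linear system of $\Gamma ^{+}=\gamma +N\sum C_{i}$. Adding a curve $C_{i}$ to a divisor does not change any $y_{a}$. Moreover $\Gamma ^{+}$ lies in the image of $|\beta |$ exactly when $\Gamma $ is effective. So all the $V_{\gamma }(\beta )$ are obtained from one functor, the stalk of vanishing cycles at $\Gamma ^{+}$ in degree $-r-g$. Corollary \ref{functor} applies.
\end{proof}

\subsection{Critical points of $\ell $}

Fix $\beta $ with $\Gamma $ effective. Let $\mathcal{M}\rightarrow \Delta $ be the part of the relative moduli space lying over a small neighborhood of $\Gamma $ in the relative linear system. We shrink this neighborhood as needed. We regard $y_{a}$ and $\ell $ as functions on $\mathcal{M}$, and take all differentials relative to $\Delta $.

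A sheaf $F\in \mathcal{M}$ is a line bundle on its smooth support near $D^{\prime }$. So $F\otimes K(D^{\prime })$ is defined, as are the residues of a map $F\rightarrow F\otimes K(D^{\prime })$.

\begin{lemma}
\label{residue}We have $\sum_{a=1}^{s}c_{a}\,dy_{a}=0$ at $F$ if and only if there is a map $F\rightarrow F\otimes K(D^{\prime })$ with residues $c_{a}$. This map is unique. The same holds for families over any complex space mapping to $\mathcal{M}$.
\end{lemma}

\begin{proof}
The quotient of $F\otimes K(D^{\prime })$ by $F\otimes K$ is a sum of $s$ skyscraper sheaves $Q_{a}$ of length one. Lemma \ref{ext} and Serre duality give an exact sequence
\begin{equation}
0\rightarrow Hom(F,F\otimes K(D^{\prime }))\rightarrow \mathbb{C}^{s}\overset{\delta }{\rightarrow }Ext^{1}(F,F\otimes K)=Ext^{1}(F,F)^{\ast }.  \label{seq}
\end{equation}
Let $\epsilon _{a}\in Ext^{1}(Q_{a},F\otimes K)$ be the extension class. The value of $\delta $ on the $a$-th basis vector is the functional
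\begin{equation*}
v\mapsto v\circ \epsilon _{a}\in Ext^{2}(Q_{a},F\otimes K)=Hom(F,Q_{a})^{\ast }=\mathbb{C}.
\end{equation*}
This is computed locally at the support of $Q_{a}$.

Replace $w$ by $w-w_{B}(z)$, where $B$ is the support of $F$. This preserves $z$, $dz\wedge dw$ and $dy_{a}$, and makes $F=O/(w)$. Locally $v$ is a deformation $O[\varepsilon ]/(w-\varepsilon u(z))$, and $dy_{a}(v)=u(0)$. The map $u\mapsto v\circ \epsilon _{a}$ is $O$-linear. It is surjective because the local group $Ext^{2}(F(D^{\prime }),F)$ vanishes. Hence it is $u\mapsto \kappa \,u(0)$ for a universal constant $\kappa \neq 0$. Thus $\delta (c)=\kappa \sum c_{a}\,dy_{a}$.

The groups $Ext^{\ast }(F,F\otimes K)$ have constant dimensions $0,\beta ^{2}+1,1$ on the manifold $\mathcal{M}$. So they form vector bundles which commute with base change. The formula for $\delta $ is an identity of bundle maps, and (\ref{seq}) holds after any base change.
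\end{proof}

A divisor close to $\Gamma $ has exactly one component $A$ of positive degree, and $A$ has multiplicity one. Indeed, limits of components are subdivisors of $\Gamma $, and only one of them can contain $\gamma $. We call $A$ the \emph{main component}. It contains $D^{\prime }$. For $t\neq 0$ it is the whole divisor, since $-K$ is ample.

A map $F\rightarrow F\otimes K(D^{\prime })$ acts on the line bundle $\nu ^{\ast }F/$torsion on $\widetilde{A}$. So it induces a section of $\nu ^{\ast }K(D^{\prime })$ with the same residues. By Lemma \ref{residue} and (\ref{vanish}) for $\gamma $, it follows that $dy_{1},\ldots ,dy_{r}$ are independent along $\pi ^{-1}(\Gamma )$. After shrinking,
\begin{equation*}
\mathcal{N}:=\pi ^{-1}(\Lambda )\rightarrow \Delta
\end{equation*}
is therefore smooth of relative dimension $d=\beta ^{2}+1-r$.

Let $Crit\subset \mathcal{N}$ be the relative critical space of $\ell $. On $Crit$ we have $d\ell +\sum_{a\leq r}\mu _{a}\,dy_{a}=0$ for unique holomorphic functions $\mu _{a}$. Lemma \ref{residue} gives a holomorphic family of maps
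\begin{equation*}
\theta _{F}:F\rightarrow F\otimes K(D^{\prime }),\qquad F\in Crit,
\end{equation*}
whose residues for $a>r$ are the $\lambda _{a}$.

The next proposition excludes curves of higher genus. It is the reason for lifting to a space in which the $C_{i}$ are contracted.

\begin{proposition}
\label{genus}After shrinking, for every $F\in Crit$ the main component $A$ of its support has genus $g$, and the lift $\widetilde{A}\rightarrow P$ defined by $\theta _{F}$ is an embedding.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples $F_{j}$ whose supports converge to $\Gamma $. As $\pi $ is proper, we may assume that $F_{j}\rightarrow F_{\infty }\in Crit$. The section on $\widetilde{\gamma }$ induced by $\theta _{F_{\infty }}$ has the same residues as $\theta $ for $a>r$. By (\ref{vanish}), it equals $\theta $.

Let $R\subset P$ be the embedded curve $\widetilde{\gamma }$, and let $R_{j}$ be the cycle obtained by pushing forward $\widetilde{A}_{j}$. Polarize $P$ by the section at infinity plus a large multiple of $O(1,1)$. The curves $A_{j}$ and $\gamma $ both have degree $k$, so $R_{j}$ and $R$ have the same degree on $O(1,1)$. The section on $\widetilde{A}_{j}$ has at most $s$ simple poles, while $\theta $ has exactly $s$. Hence $\deg R_{j}\leq \deg R$.

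After passing to a subsequence, the $R_{j}$ converge in a Chow variety of $P$. In the chosen charts, $A_{j}\rightarrow \gamma $ and $\theta _{F_{j}}\rightarrow \theta $. So the limit cycle contains an open piece of $R$, and hence all of $R$. By the degree bound it equals $R$, with multiplicity one.

Cover the smooth curve $R$ by finitely many coordinate polydiscs in which it is the first axis. For large $j$, the cycle $R_{j}$ lies in their union. In each polydisc it projects properly to the first axis with degree one. It is therefore the graph of a holomorphic map, and these maps converge to zero. Thus $R_{j}$ is reduced, smooth and $C^{1}$-close to $R$, so it has genus $g$. It follows that $\widetilde{A}_{j}\rightarrow R_{j}$ has degree one and is an isomorphism. This contradicts the choice of $F_{j}$.
\end{proof}

\begin{corollary}
\label{isolated}After shrinking, all critical points of $\ell $ on $\mathcal{N}_{0}$ lie in $\pi ^{-1}(\Gamma )$.
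\end{corollary}

\begin{proof}
By Proposition \ref{genus}, their supports belong to the finite set of divisors $\Gamma (\gamma ^{\prime },\beta )$ with $\gamma ^{\prime }\in \mathcal{G}$.
\end{proof}

\begin{proposition}
\label{Morse}Let $t\neq 0$.

$(i)$ The critical locus of $\ell $ on $\mathcal{N}_{t}$ is the disjoint union of the sets
\begin{equation*}
\mathcal{J}_{A}=\{\nu _{\ast }L\mid L\in Pic^{g}(\widetilde{A})\},
\end{equation*}
where $A$ runs over the integral curves of genus $g$ in $\Lambda _{t}$.

$(ii)$ The critical space is smooth of dimension $g$. Thus the Hessian of $\ell $ is nondegenerate in the normal directions.

$(iii)$ On $\mathcal{J}_{A}$, the vanishing cycle complex $\phi _{\ell -\ell (A)}\mathbb{C}$ is the constant sheaf $\mathbb{C}$ in degree $d-g$.
\end{proposition}

\begin{proof}
$(i)$ Let $A$ be such a curve. By (\ref{vanish}), there is a section of $\nu ^{\ast }K(D^{\prime })$ with residues $\lambda _{a}$ for $a>r$. It acts on every sheaf $\nu _{\ast }L$. These sheaves are stable with $\chi =1$, and they are critical by Lemma \ref{residue}.

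Conversely, let $F$ be critical. Its support $A$ is integral, and has genus $g$ by Proposition \ref{genus}. Away from $D^{\prime }$, the embedding into $P$ factors through the total space of $K$. So in a local trivialization of $K$, we have $O_{A}[\theta _{F}]=\nu _{\ast }O_{\widetilde{A}}$. Near $D^{\prime }$ the curve is already smooth. Hence the rank one torsion free sheaf $F$ is a module over $\nu _{\ast }O_{\widetilde{A}}$, and $F=\nu _{\ast }L$. Here $L=\nu ^{\ast }F/$torsion is determined by $F$, so $\dim \mathcal{J}_{A}=g$.

$(ii)$ A tangent vector to the critical space at $F=\nu _{\ast }L$ gives a first order deformation $(F_{\varepsilon },\theta _{\varepsilon })$ of $(F,\theta _{F})$. Away from $D^{\prime }$, this pair is a flat deformation of the sheaf $L$ on the total space of $K$. By Nakayama's lemma it is locally cyclic. So it is a line bundle on a flat deformation of the smooth curve $\widetilde{A}\setminus D^{\prime }$. Near $D^{\prime }$, the sheaf $F_{\varepsilon }$ is a line bundle on its smooth support.

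These descriptions glue. They give $F_{\varepsilon }=(\nu _{\varepsilon })_{\ast }L_{\varepsilon }$, where $\nu _{\varepsilon }$ is a first order deformation of $\nu :\widetilde{A}\rightarrow X_{t}$, with varying source, and $L_{\varepsilon }$ is a line bundle.

Since $\nu $ is an immersion, $\nu _{\varepsilon }$ is classified by a section of $N_{\nu }=\omega _{\widetilde{A}}\otimes \nu ^{\ast }K^{-1}$. This section vanishes on $D$ because $y_{1},\ldots ,y_{r}$ vanish on $\mathcal{N}_{t}$. But
\begin{equation*}
H^{0}(N_{\nu }(-D))=H^{1}(\nu ^{\ast }K(D))^{\ast }=0.
\end{equation*}
So $\nu _{\varepsilon }$ is trivial, and the tangent vector comes from $Pic^{g}(\widetilde{A})$. The tangent space has dimension at most $g$. This proves $(ii)$, and shows that $\mathcal{J}_{A}\cong Pic^{g}(\widetilde{A})$.

$(iii)$ By $(ii)$, the complex is a rank one local system in degree $d-g$. We must show that it is trivial. Let $G\rightarrow \Lambda _{t}$ be the relative generalized Jacobian of the family of integral curves. It is smooth, and it acts on $\mathcal{N}_{t}$ by tensor product. The action and the projection $G\times _{\Lambda _{t}}\mathcal{N}_{t}\rightarrow \mathcal{N}_{t}$ are smooth maps which pull back $\ell $ to the same function.

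Vanishing cycles commute with smooth pullback. So our local system becomes constant under an orbit map $Pic^{0}(A)\rightarrow \mathcal{J}_{A}$. This map is a fiber bundle whose fiber is the connected kernel of $Pic^{0}(A)\rightarrow Pic^{0}(\widetilde{A})$. It is therefore surjective on fundamental groups, and the local system is trivial.
\end{proof}

\subsection{Proof of Theorem \protect\ref{local}}

\begin{proof}
By Proposition \ref{isrep}, we only need to compute dimensions. If $\Gamma $ is not effective, both sides are zero. Otherwise, proper base change gives
\begin{equation*}
V_{\gamma }(\beta )=H^{d-g}(\pi ^{-1}(\Gamma ),\phi _{\ell }\mathbb{C}_{\mathcal{N}_{0}}).
\end{equation*}
Embed the relative linear system locally in $\mathbb{C}^{N}\times \Delta $, with $\Gamma $ at the origin. Let $\rho $ be the pullback to $\mathcal{N}$ of the squared norm on $\mathbb{C}^{N}$. By Corollary \ref{isolated}, Lemma \ref{conserve} of the Appendix applies. We take its $\epsilon $ small enough to exclude all the other divisors $\Gamma (\gamma ^{\prime },\beta )$.

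For small $t\neq 0$, Lemma \ref{limit} shows that the curves of genus $g$ in $\Lambda _{t}$ with $\rho \leq \epsilon $ and $|\ell |\leq \tau $ are exactly those converging to $\Gamma $. There are $m(\gamma ,\beta )$ of them. Lemma \ref{conserve} and Proposition \ref{Morse} give
\begin{equation*}
H^{j}(\pi ^{-1}(\Gamma ),\phi _{\ell }\mathbb{C}_{\mathcal{N}_{0}})\cong \bigoplus_{A}H^{j-d+g}(\mathcal{J}_{A}),
\end{equation*}
where the sum is over these curves. Taking $j=d-g$ proves the theorem.
\end{proof}

\begin{corollary}
\label{bundle}The representation $V_{g,k}=\bigoplus_{\gamma \in \mathcal{G}}V_{\gamma }$ has weight multiplicities $N_{g,\beta }$. The bundle $\bigoplus_{\beta }V_{g,k}(\beta )\otimes O(\beta )$ is a representation bundle of $\mathcal{E}_{0}^{E_{n}}$.
\end{corollary}

\begin{proof}
The first statement follows from (\ref{sum}). For the second, choose the line bundles $O(\beta )$ multiplicatively in $\beta $, using a basis of the Picard group. Grade $E_{n}$ by giving $f_{i}$ and $e_{i}$ the classes $C_{i}$ and $-C_{i}$. The action respects this grading. So the root space of class $\alpha $ gives maps $O(\alpha )\otimes V_{g,k}(\beta )\otimes O(\beta )\rightarrow V_{g,k}(\alpha +\beta )\otimes O(\alpha +\beta )$, and these define the required action.
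\end{proof}

\begin{remark}
By the Weyl character formula, the numerical content of Theorem \ref{main} is the family of inequalities
\begin{equation*}
\sum_{w\in W(E_{n})}\det (w)\,N_{g,\,w(\lambda +\varrho )-\varrho }\geq 0.
\end{equation*}
Here $\lambda $ is any class of positive degree with $\lambda \cdot C_{i}\geq 0$ for all $i$, and $\varrho \in K^{\perp }\otimes \mathbb{Q}$ is defined by $\varrho \cdot C_{i}=1$.
\end{remark}

\begin{remark}
We do not prove the analogue of Theorem \ref{main} for $n\geq 9$. An $\widehat{E}_{8}$ curve cannot be contracted birationally, so the proof of Proposition \ref{genus} does not apply.
\end{remark}

\section{BPS numbers of $X_{n}$ with $n\leq 9$}

In this section $3\leq n\leq 9$. On any $X_{p}$, define $\mathcal{A}_{\beta }$ as in \S 2.3 and put
\begin{equation*}
H_{\beta }^{i,j}=H^{j}(|\beta |,{}^{p}\mathcal{H}^{i}\mathcal{A}_{\beta }),\qquad b_{\beta }^{i,j}=\dim H_{\beta }^{i,j}.
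\end{equation*}
The refined BPS numbers \cite{HST} are defined by
\begin{equation*}
\sum_{i,j}b_{\beta }^{i,j}x^{i}y^{j}=\sum_{j_{L},j_{R}}N_{\beta }^{j_{L},j_{R}}\chi _{j_{L}}(x)\chi _{j_{R}}(y),
\end{equation*}
where $\chi _{m}(x)=x^{-2m}+x^{-2m+2}+\cdots +x^{2m}$ for $m\in \frac{1}{2}\mathbb{Z}_{\geq 0}$.

\begin{theorem}
\label{BPS}These numbers do not depend on $p$. For each $k\geq 1$,

$(i)$ given $(i,j)$, there is a representation $V$ of degree $k$ with $\dim V(\beta )=b_{\beta }^{i,j}$;

$(ii)$ if $n\leq 8$, given $(j_{L},j_{R})$, there is one with $\dim V(\beta )=N_{\beta }^{j_{L},j_{R}}$.
\end{theorem}

The proof uses two classes in $H^{2}(M(\beta ))$. Let $\mathcal{F}$ be a universal sheaf and $q$ the projection to $M(\beta )$. For a class $u$ in the Grothendieck group of $X_{p}$, put $c(u)=c_{1}(Rq_{\ast }(\mathcal{F}\otimes u))$. If $\chi (F\otimes u)=0$, this is independent of the choice of $\mathcal{F}$. Set
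\begin{equation*}
\xi =c([O_{pt}])=\pi ^{\ast }c_{1}(O(1)),\qquad \eta =c([O_{E}]-k[O]).
\end{equation*}
Both classes are locally constant in $p$. They induce commuting maps $\xi :H_{\beta }^{i,j}\rightarrow H_{\beta }^{i,j+2}$ and $\eta :H_{\beta }^{i,j}\rightarrow H_{\beta }^{i+2,j}$.

\begin{lemma}
\label{Lefschetz}The spaces $H_{\beta }^{i,j}$, with these operators, form local systems on $E^{n}$. For $j\geq 0$, the map $\xi ^{j}:H_{\beta }^{i,-j}\rightarrow H_{\beta }^{i,j}$ is an isomorphism. For $n\leq 8$ and $i\geq 0$, so is $\eta ^{i}:H_{\beta }^{-i,j}\rightarrow H_{\beta }^{i,j}$.
\end{lemma}

\begin{proof}
We use the decomposition theorem and the two hard Lefschetz theorems for a morphism from a smooth projective variety \cite{BBD}\cite{dCM}. They give the statement about $\xi $, and a decomposition of graded $\mathbb{C}[\xi ]$-modules
\begin{equation*}
H^{\ast +\beta ^{2}+1}(M(\beta ))\cong \bigoplus_{i}H_{\beta }^{i,\ast -i}.
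\end{equation*}
The Jordan strings of $\xi $ in the $i$-th summand are centered in degree $i$. So, as in \cite{dCM}, the perverse filtration is determined by the grading and the weight filtration of the nilpotent operator $\xi $. The moduli spaces form a smooth projective family, so this filtration is locally constant in $p$.

It now suffices to prove the statement about $\eta $ on a del Pezzo fiber. With the polarization $-K$, Simpson's construction \cite{S} gives an ample class
\begin{equation*}
c\left( (ka+1)[O(bE)]-(kb+1)[O(aE)]\right)
\end{equation*}
for suitable $b\gg a\gg 0$. Modulo the class of a point, $[O(aE)]=[O]+a[O_{E}]$. So this ample class is $(b-a)\eta $ plus a multiple of $\xi $. Hence $\eta $ is $\pi $-ample, and the relative hard Lefschetz theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BPS}]
By Lemma \ref{Lefschetz}, the numbers are independent of $p$, and we may work on $Y$. The functor $H^{j}({}^{p}\mathcal{H}^{i}(-))$ is unchanged by closed embeddings of linear systems. So $(i)$ follows from Corollary \ref{functor}.

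On $Z_{i}(\beta )$, the two universal sheaves differ, up to twists from the base, by $S_{i}\boxtimes L$ for a line bundle $L$. For both classes $u$ above, $\chi (S_{i}\otimes u)=0$. So the two pullbacks of $\xi $ agree, and so do those of $\eta $. Hence $\xi $ and $\eta $ commute with the Hecke operators, and
\begin{equation*}
\bigoplus_{\deg \beta =k}H_{\beta }^{-2j_{L},-2j_{R}}\Big/\left( \eta H_{\beta }^{-2j_{L}-2,-2j_{R}}+\xi H_{\beta }^{-2j_{L},-2j_{R}-2}\right)
\end{equation*}
is a representation of degree $k$. For $n\leq 8$, the two Lefschetz decompositions show that its $\beta $-summand has dimension $N_{\beta }^{j_{L},j_{R}}$.
\end{proof}

\section{Appendix}

We first recall convolution \cite[\S \S 2.7, 8.6]{CG}. Let $\pi _{a}:M_{a}\rightarrow B$ be proper maps from smooth varieties of dimensions $d_{a}$. Then
\begin{equation*}
Hom(R\pi _{1\ast }\mathbb{C}[d_{1}],R\pi _{2\ast }\mathbb{C}[d_{2}+m])=H_{d_{1}+d_{2}-m}^{BM}(M_{1}\times _{B}M_{2}),
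\end{equation*}
and composition corresponds to convolution. Convolution commutes with restriction to open subsets of $M_{1}\times M_{3}$. If two smooth correspondences are transverse over $M_{2}$, their convolution is the pushforward of the fundamental class of their fiber product.

Next we recall why the Serre relations hold in Corollary \ref{functor}. Under the $i$-th $\mathfrak{sl}_{2}$, each sum $\bigoplus_{m}V(\beta +mC_{i})$ is a finite dimensional module. So is the space of linear maps between two such sums. For $j\neq i$, the operator $f_{j}$ commutes with $e_{i}$ and has weight $C_{i}\cdot C_{j}$. Hence $ad(f_{i})^{1+C_{i}\cdot C_{j}}f_{j}=0$. The relation for the $e$'s is proved in the same way.

Finally, we normalize $\phi _{\ell }$ so that the stalk of $\phi _{\ell }\mathbb{C}$ is the cohomology of a small ball relative to its Milnor fiber. For a nondegenerate critical point in dimension $e$, it is $\mathbb{C}$ in degree $e$. This functor commutes with proper direct images and smooth pullbacks \cite{Di}. We need the following standard conservation principle.

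\begin{lemma}
\label{conserve}Let $t:\mathcal{N}\rightarrow \Delta $ be a holomorphic submersion and $\ell $ a holomorphic function on $\mathcal{N}$. Let $\rho \geq 0$ be a smooth function such that $(\rho ,t)$ is proper over a neighborhood of $(0,0)$. Suppose that $\ell $ vanishes on $Z=\{\rho =t=0\}$, and that all critical points of $\ell |_{\mathcal{N}_{0}}$ lie in $Z$. Then there are arbitrarily small $\epsilon ,\tau >0$ such that, for all sufficiently small $t$,
\begin{equation*}
H^{\ast }(Z,\phi _{\ell }\mathbb{C}_{\mathcal{N}_{0}})\cong \bigoplus_{\mathcal{J}}H^{\ast }(\mathcal{J},\phi _{\ell -\ell (\mathcal{J})}\mathbb{C}_{\mathcal{N}_{t}}).
\end{equation*}
Here $\mathcal{J}$ runs over the connected components of the critical locus of $\ell |_{\mathcal{N}_{t}}$ in $\Omega _{t}=\mathcal{N}_{t}\cap \{\rho \leq \epsilon ,\ |\ell |\leq \tau \}$.
\end{lemma}

\begin{proof}
By Sard's theorem, choose a small regular value $\epsilon $ of $\rho $ on the manifold $\{\ell =t=0\}\setminus Z$. Then $(\rho ,\ell ,t)$ is a submersion along the compact set $\{\rho =\epsilon ,\ \ell =t=0\}$. So it remains one along $\rho =\epsilon $ for $|\ell |\leq \tau $ and $t$ small, if $\tau $ is small.

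By compactness, the critical values of $\ell $ in $\Omega _{t}$ tend to zero with $t$. Ehresmann's theorem for manifolds with corners now shows that the pairs $(\Omega _{t},\Omega _{t}\cap \ell ^{-1}(\tau ))$ are diffeomorphic for all small $t$, including $t=0$.

For each such $t$, the proper map $\ell $ from $\Omega _{t}$ to the disc is a fibration away from finitely many critical values, and it is submersive on $\rho =\epsilon $. Retract the disc onto small discs around these values, joined to $\tau $ by otherwise disjoint paths. By excision, the cohomology of the pair is the direct sum of the vanishing cycle cohomologies at the critical values. Comparing $t=0$ with $t\neq 0$ gives the result.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} D. Abramovich and A. Bertram, \emph{The formula $12=10+2\times 1$ and its generalizations: counting rational curves on $\mathbb{F}_{2}$}, Contemp. Math. 276 (2001).

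\bibitem{B} A. Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. 97 (1999).

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'{e}risque 100 (1982).

\bibitem{CH} L. Caporaso and J. Harris, \emph{Counting plane curves of any genus}, Invent. Math. 131 (1998).

\bibitem{dCM} M. A. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'{E}cole Norm. Sup. 38 (2005).

\bibitem{CL} Y. Chen and N. C. Leung, \emph{Affine $ADE$ bundles over complex surfaces with $p_{g}=0$}, arXiv preprint (2013).

\bibitem{CL2} Y. Chen and N. C. Leung, \emph{$ADE$ bundles over surfaces}, arXiv:2210.08771.

\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"{a}user, 1997.

\bibitem{De} M. Demazure, \emph{Surfaces de Del Pezzo II--V}, Lecture Notes in Math. 777, Springer, 1980.

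\bibitem{Di} A. Dimca, \emph{Sheaves in topology}, Springer, 2004.

\bibitem{FGS} B. Fantechi, L. G\"{o}ttsche and D. van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. 8 (1999).

\bibitem{FM} R. Friedman and J. W. Morgan, \emph{Exceptional groups and del Pezzo surfaces}, arXiv:math/0009155.

\bibitem{GP} L. G\"{o}ttsche and R. Pandharipande, \emph{The quantum cohomology of blow-ups of $\mathbb{P}^{2}$ and enumerative geometry}, J. Differential Geom. 48 (1998).

\bibitem{HST} S. Hosono, M.-H. Saito and A. Takahashi, \emph{Relative Lefschetz action and BPS state counting}, Internat. Math. Res. Notices (2001).

\bibitem{HKP} M.-X. Huang, A. Klemm and M. Poretschkin, \emph{Refined stable pair invariants for E-, M- and $[p,q]$-strings}, arXiv:1308.0619.

\bibitem{L} N. C. Leung, \emph{$ADE$-bundles over rational surfaces, configuration of lines and rulings}, arXiv:math/0009192.

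\bibitem{MS} L. Migliorini and V. Shende, \emph{Higher discriminants and the topology of algebraic maps}, Algebr. Geom. 5 (2018).

\bibitem{N} H. Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. 91 (1998).

\bibitem{N2} H. Nakajima, \emph{Convolution on homology groups of moduli spaces of sheaves on K3 surfaces}, Contemp. Math. 322 (2003).

\bibitem{S} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'{E}S 79 (1994).

\bibitem{V} R. Vakil, \emph{Counting curves on rational surfaces}, Manuscripta Math. 102 (2000).

\bibitem{Y} K. Yoshioka, \emph{An action of a Lie algebra on the homology groups of moduli spaces of stable sheaves}, arXiv:math/0605163.
\end{thebibliography}

\end{document}
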